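\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}[proposition]{\bf Remark}

\title[Collapse in a kinetic model of chemotaxis]{The law of collapse for a kinetic model of chemotaxis via light cones and renewal theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how solutions of the planar Othmer-Dunbar-Alt model of chemotaxis blow up when the cells have constant speed and the turning kernel grows linearly with the local gradient of the signal. Blow-up was obtained in \cite{BC2} by a virial argument, which gives no information on the singularity.

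We prove that every spherically symmetric solution which blows up at a time $t_*$ forms a Dirac mass of explicit weight, at the length scale $(t_*-t)|\log(t_*-t)|^{-\gamma}$. The exponent $\gamma$ depends only on the angular shape of the kernel and is given by an explicit equation. When the bias is linear in the velocity we also find the limiting profile and the exact constants. The equation for the signal may be elliptic or parabolic.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the formation of singularities in the Othmer-Dunbar-Alt model \cite{alt,ODA}. The model describes cells which run along straight lines and turn at random times, with a bias caused by a chemical that they emit. Its diffusion limit is the Keller-Segel system \cite{CMPS}, whose best known feature in the plane is chemotactic collapse: a definite amount of mass concentrates at a point in finite time. We ask whether the same event takes place at the kinetic level, and by what law.

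The density of cells $f(t,x,v)$, $x\in\R^2$, and the signal $S(t,x)$ solve
\begin{subequations}\label{Alt}
\begin{align}
&\partial_t f+v\cdot\nabla_x f=\int_V\big(T[S](t,x,v)f(t,x,v')-T[S](t,x,v')f(t,x,v)\big)\,dv',\\
&\alpha\,\partial_tS+\beta S-\Delta S=\rho:=\int_Vf\,dv,\qquad \alpha\in\{0,1\},\ \beta\ge0 .
\end{align}
\end{subequations}
The speed is constant: $V$ is the unit circle and $dv$ is the uniform probability measure. If $\alpha=\beta=0$, then $\nabla S$ is the Newtonian field of $\rho$. The rate of turning into the direction $v$ is
\begin{equation}\label{kernel}
T[S]=\nu+|\nabla S|\,\phi\Big(v\cdot\frac{\nabla S}{|\nabla S|}\Big),
\end{equation}
where $\nu\ge0$ and $\phi:[-1,1]\to[0,\infty)$ is Lipschitz. We assume that the bias is attractive, that is $\phi_1>0$, where
\begin{equation}\label{param}
\phi_0=\int_V\phi(v_1)\,dv,\quad \phi_1=\int_Vv_1\phi(v_1)\,dv,\quad M_c=\frac{4\pi}{\phi_1},\quad \mu=\frac{2\phi_0}{\phi_1}>2 .
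\end{equation}

The first results on the nonlinear problem gave global existence for kernels in which the signal is measured at $x+v$ or $x-v'$ \cite{CMPS,HKS,BCGP}. The authors of \cite{BCGP} close by asking what happens without this delocalization. In the plane solutions are still global if the kernel is sublinear in $\|\nabla S\|_{L^\infty}$ (see \cite{BC1} and the discussion in \cite{BC2}), so \eqref{kernel} is the borderline case.

Bournaveas and Calvez \cite{BC2} studied the kernel $\chi(v\cdot\nabla S)_+$ with $\alpha=0$ and spherical symmetry. They proved global existence for small mass and blow-up for large mass. Their main velocity set is a disc; for the circle their blow-up criterion is $M>16\pi/\chi=M_c$, where $M$ is the total mass. Simulations are reported in \cite{CY}. Blow-up is proved in \cite{BC2} by contradiction. To our knowledge it has remained unknown whether a Dirac mass forms, how heavy it is, and how fast it concentrates.

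For the parabolic-elliptic Keller-Segel system these questions have a long history. The collapsing mass is quantized \cite{Suzuki}. A solution concentrating at a scale of order $\sqrt{t_*-t}\,\exp(-\sqrt{|\log(t_*-t)|/2})$ was constructed by Herrero and Vel\'azquez \cite{HV} and shown to be stable in \cite{RS,CGMN}. Mizoguchi \cite{Miz} proved that all radial blow-up solutions follow this law; see \cite{BuCo} for the resulting classification. These works use parabolic comparison or the spectral analysis of an explicit steady state. We have neither tool for \eqref{Alt}--\eqref{kernel}.

Throughout the paper $f_0\ge0$ is continuous, bounded and integrable, and $f_0(\Theta x,\Theta v)=f_0(x,v)$ for all rotations $\Theta$. If $\alpha=1$, then $S_0\in H^3(\R^2)$ is radial. The usual contraction argument (compare \cite[Section 2]{BC2}) gives a unique maximal solution on $[0,t_*)$. It is continuous, nonnegative, rotation invariant, and bounded on compact time intervals. If $t_*<\infty$, it is unbounded and we say that it blows up. Such solutions exist for every $M>M_c$ and all $\alpha,\beta,\nu$, see Remark \ref{rem:exist}. We write
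\[\tau=t_*-t .\]

Our first result says that the singularity is a Dirac mass whose weight does not depend on the solution.

\begin{theorem}\label{thm1}
Suppose that $f$ blows up. Then $f$ stays bounded outside every neighbourhood of $x=0$, and there is $\rho_*\in L^1(\R^2)$ such that
\[\rho(t)\rightharpoonup M_c\,\delta_{x=0}+\rho_*\qquad\text{as }t\to t_*,\]
weakly in the sense of measures.
\end{theorem}

When $\nu>0$, the number $M_c$ is the critical mass of the formal diffusion limit $\nu\,\partial_t\rho=\operatorname{div}(\frac12\nabla\rho-\phi_1\rho\nabla S)$. The speed of the collapse, however, is not that of the Keller-Segel system. We shall see that the equation
\begin{equation}\label{sigma}
\frac{\mu}{\phi_0}\int_V\int_0^\infty\phi(v_1)\,(\cosh u-v_1\sinh u)^{\sigma}e^{-\mu u}\,du\,dv=1
\end{equation}
has exactly one root $\sigma\in(2,\mu)$. Our main result is the following.

\begin{theorem}\label{thm2}
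Let $\gamma=1/(\sigma-2)$. There are constants $c,C>0$, depending only on $\phi$, such that every solution which blows up satisfies, for $t$ close to $t_*$,
\begin{equation}\label{rate}
c\,\frac{|\log\tau|^{2\gamma}}{\tau^2}\le\|\rho(t)\|_{L^\infty}\le\|f(t)\|_{L^\infty}\le C\,\frac{|\log\tau|^{2\gamma}}{\tau^2},
\end{equation}
\begin{equation}\label{onescale}
\Big|\int_{|x|<r}\rho(t,x)\,dx-M_c\Big|\le\frac{C}{r}\,\frac{\tau}{|\log\tau|^{\gamma}}\qquad(0<r\le\tau).
\end{equation}
Moreover, for small $r$,
\begin{equation}\label{residual}
\frac{c}{|\log r|^{\gamma}}\le\int_{|x|<r}\rho_*\,dx\le\frac{C}{|\log r|^{\gamma}} .
\end{equation}
\end{theorem}

So there is a single rate, with no exceptional solutions, and self-similar blow-up never occurs. For the kernel of \cite{BC2} we have $\mu=8/\pi$ and hence $\gamma>\pi/(8-2\pi)$. A numerical evaluation, not used below, gives $\sigma\approx2.46$.

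If the bias is linear in $v$, everything can be computed.

\begin{theorem}\label{thm3}
Let $T[S]=\nu+\phi_0|\nabla S|+\chi\,v\cdot\nabla S$ with $0<\chi\le\phi_0$, so that $M_c=8\pi/\chi$ and $\mu=4\phi_0/\chi$. Then $\gamma=1$. Suppose that $f$ blows up, and put
\[\lambda(t)=\frac{3\pi\mu}{16(2\mu^2-3)}\;\frac{t_*-t}{|\log(t_*-t)|} .\]
Then, as $t\to t_*$,
\[\lambda(t)^2f(t,\lambda(t)x,v)\longrightarrow\frac{8}{\chi(1+|x|^2)^2}\]
locally uniformly, and $\lambda(t)^2\rho(t,\lambda(t)x)$ converges to the same limit uniformly on $\R^2$. Moreover
\[\int_{|x|<r}\rho_*\,dx\sim\frac{9\pi^2\mu^2}{128(2\mu^2-3)}\;\frac{M_c}{|\log r|}\qquad\text{as }r\to0 .\]
\end{theorem}

The proofs take place in the backward light cone $|x|<\tau$, which cells can leave but cannot enter. This point of view comes from the theory of wave maps, see \cite{Struwe}. Let $\delta(t)$ be the amount by which the mass in the cone exceeds the critical mass. The virial identity of \cite{BC2}, restricted to the cone, shows that the aggregate has size comparable to $\tau\delta$. A cell of the aggregate escapes from the cone when it fails to fall back to the centre before time $t_*$. The falling time solves a random affine equation, and by the theorem of Kesten and Goldie \cite{Kesten,Goldie} its tail decays with the power $\sigma$. This leads to $-\tau\delta'\asymp\delta^{\sigma-1}$ on average, and hence to Theorem \ref{thm2}. The argument uses only test functions and positivity. In particular we never need to know the profile of the aggregate.

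\section{Light cones and homogeneous test functions}

This section gathers the identities and the test functions on which the proofs rest. We write $r=|x|$, $\xi=v\cdot x/r$ and $\av{g}=\int_Vg\,dv$. Integrals without differentials are taken in $(x,v)$, with arc length in $x$ when they are over a circle. From now on we multiply $f$ by $\phi_0/2\pi$, which turns $M_c$ into $\mu$, and we set
\[m(t,r)=\int_{|x|<r}\rho\,dx,\qquad k(\xi)=\frac{\phi(-\xi)}{\phi_0},\qquad\text{so that}\quad\av{k}=1,\quad\av{\xi k}=-\frac2\mu .\]
The parameters $\alpha,\beta,\nu$ produce only a bounded perturbation.

\begin{proposition}\label{prop:red}
The function $f$ solves
\begin{equation}\label{eq}
\partial_tf+v\cdot\nabla_xf=T\rho-\av{T}f,\qquad T=\frac{m(t,r)}{r}\,k(\xi)+b(t,x,v)\ge0 .
\end{equation}
If $t_*<\infty$, then $|b|\le b_0$ for some constant $b_0$. For $t\le1$ we have $|b|\le C(1+t^{-1/2})$, where $C$ depends on $f_0$ only through $M$.
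\end{proposition}

\begin{proof}
In the original normalization $2\pi r\,\partial_rS=\int_{|x|<r}(\alpha\partial_tS+\beta S-\rho)\,dx$. Since $T[S]$ is a Lipschitz function of $\nabla S$, it is enough to bound $r^{-1}\int_{|x|<r}(\alpha\partial_tS+\beta S)\,dx$. A function in $L^2$ contributes at most a multiple of its norm. If $\alpha=0<\beta$, then $\|S\|_{L^2}\le CM$.

If $\alpha=1$, put $P_t=e^{t(\Delta-\beta)}$ and $j=\av{vf}$. Then $\|S\|_{L^2}\le\|S_0\|_{L^2}+CMt^{1/2}$ and
\[\partial_tS=P_t(\Delta S_0-\beta S_0+\rho_0)-\int_0^t\operatorname{div}P_h\,j(t-h)\,dh .\]
We have $\|P_t\rho_0\|_{L^2}\le\min(\|\rho_0\|_{L^2},CMt^{-1/2})$. Also $\|j\|_{L^1}\le M$ and $|\nabla P_h\mathbf 1_{|x|<r}|\le C\min(h^{-1/2},r^2h^{-3/2})$. So the integral of the last term over the disc is at most $CMr$ in absolute value.
\end{proof}

Our test functions $\varphi(t,x,v)$ are locally bounded and absolutely continuous along the characteristics that miss $x=0$, with derivative locally $O(1/r)$. Define
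\[\cL\varphi=\partial_t\varphi+v\cdot\nabla_x\varphi+\av{T\varphi}-\av{T}\varphi ,\]
and let $\cL_*$ be the same operator with $T$ replaced by $\mu k(\xi)/r$. Then
\begin{equation}\label{diff}
|\cL\varphi-\cL_*\varphi|\le2\Big(\frac{|m-\mu|}{r}+b_0\Big)\sup_v|\varphi| .
\end{equation}
Because $T\ge0$, we have $\cL\min(\varphi_1,\varphi_2)\le\cL\varphi_i$ almost everywhere on the set where the minimum equals $\varphi_i$. For a maximum the inequality is reversed.

Fix any $t_1$ and let $\tau_1=t_1-t$. Integration along characteristics gives
\begin{equation}\label{cone}
\frac{d}{dt}\int_{r<\tau_1}\varphi f=\int_{r<\tau_1}f\,\cL\varphi-\int_{r=\tau_1}(1+\xi)\,\varphi f .
\end{equation}
Since $\partial_rm=2\pi r\rho$ and $\partial_tm=-2\pi r\av{\xi f}$, we have
\begin{equation}\label{mono}
|\partial_tm|\le\partial_rm,\qquad\av{f\,\cL(\omega m)}=m\,\av{f\,\cL\omega}\quad\text{for }\omega=\omega(t,r).
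\end{equation}
With the cone of vertex $t_1$ we associate the quantities
\[N(t)=m(t,\tau_1),\qquad L(t)=\int_{r<\tau_1}rf,\qquad W(t)=\int_{r<\tau_1}r(m+\xi)f .\]
Note that $N'=-\int_{r=\tau_1}(1+\xi)f\le0$. The next statement is a local form of the identity of \cite{BC2}.

\begin{proposition}[Virial identity]\label{prop:virial}
We have
\begin{equation}\label{virial}
W'=N\Big(1-\frac N\mu\Big)+\vartheta\,\tau_1N'+O(b_0L),\qquad N-1\le\vartheta(t)\le N+1 .
\end{equation}
Moreover, for all $R>0$ and $\kappa\in\R$,
\begin{equation}\label{coercive}
\int_{r<R}r(m-\kappa)f\ge\Big(\frac{m(t,R)}2-\kappa\Big)\int_{r<R}rf .
\end{equation}
\end{proposition}

\begin{proof}
We compute
\begin{equation}\label{xv}
\cL(x\cdot v)=1-\frac{2m}\mu-m\xi+\av{b\,x\cdot v}-\av{b}\,x\cdot v ,
\end{equation}
and $\av{f\cL(rm)}=m\av{\xi f}$ by \eqref{mono}. The terms $m\xi$ cancel, and $\int_{r<\tau_1}(1-2m/\mu)f=N(1-N/\mu)$. So \eqref{virial} follows from \eqref{cone}.

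With $m_R=m(t,R)$, integration by parts turns the left hand side of \eqref{coercive} into $\int_0^R(m_R-m)(\frac{m_R+m}2-\kappa)\,dr$. It remains to note that $\int_{r<R}rf=\int_0^R(m_R-m)\,dr$.
\end{proof}

\begin{remark}\label{rem:exist}
The argument of \cite{BC2} shows that blow-up does occur. Let $f_0$ have compact support and $M>M_c$, and define $N,L,W$ over the whole plane. Then $N>\mu$ is constant and $W\ge(\mu/2-1)L>0$.

If $\alpha=\beta=0$, then $b=\nu$ and $(W+\frac\nu2\int r^2f)'=N(1-N/\mu)<0$, so $t_*<\infty$. In the other cases $W'\le N(1-N/\mu)+C(1+t^{-1/2})W$ for $t\le1$. Hence $t_*<\infty$ if $\int rf_0$ is small in terms of $M$, $S_0$ and the coefficients.
\end{remark}

We turn to the operator $\cL_*$, which describes one cell in the field of a point mass $\mu$. Along a line $x+hv$ with $|\xi|<1$ we use the clock $u=\int_0^h|x+h'v|^{-1}dh'$. The quantities $r\pm x\cdot v$ get multiplied by $e^{\pm u}$. Therefore $|x+hv|=rA$ and $h=rB$, where
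\[A(u,\xi)=\cosh u+\xi\sinh u,\qquad B(u,\xi)=\sinh u+\xi(\cosh u-1).\]
Observe that
\begin{equation}\label{AB}
e^{-u}\le A\le e^u,\qquad0<B\le e^u,\qquad A+B=1+(1+\xi)(e^u-1)\qquad(u>0).
\end{equation}
For $0\le p<\mu$ put
\[\psi_p(\xi)=\mu\int_0^\infty e^{-\mu u}A^p\,du,\qquad\Psi_p=r^p\psi_p(\xi),\qquad\Lambda(p)=\av{k\psi_p}.\]
Equation \eqref{sigma} reads $\Lambda(\sigma)=1$.

\begin{proposition}\label{prop:psi}
We have $\frac12\le\psi_p\le\frac{\mu}{\mu-p}$ and
\begin{equation}\label{psi}
\cL_*\Psi_p=\mu\big(\Lambda(p)-1\big)r^{p-1}.
\end{equation}
There is a unique $\sigma\in(2,\mu)$ with $\Lambda(\sigma)=1$, and $\Lambda<1$ on $(0,\sigma)$.
\end{proposition}

\begin{proof}
The bounds follow from \eqref{AB}. The definition of $\Psi_p$ is Duhamel's formula for $v\cdot\nabla_x\Psi_p=\frac\mu r(\Psi_p-r^p)$, which gives \eqref{psi}.

The function $\Lambda$ is convex and $\Lambda(0)=1$. It tends to infinity as $p\to\mu$, because $A\ge\frac{1+\xi}2e^u$. Finally, from $A^2=\frac{1+\xi^2}2\cosh2u+\xi\sinh2u+\frac{1-\xi^2}{2}$ and $\av{\xi k}=-2/\mu$ we get
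\[\Lambda(2)=1-\frac{2(1-\av{\xi^2k})}{\mu^2-4}<1 .\qedhere\]
\end{proof}

We use the following result of renewal theory.

\begin{proposition}[Kesten \cite{Kesten}, Goldie {\cite[Theorem 4.1]{Goldie}}]\label{prop:KG}
Let $(A_j,B_j)$ be independent, identically distributed pairs of positive random variables, with $\log A_1$ non-arithmetic. Suppose that $\mathbb EA_1^\sigma=1$, $\mathbb EA_1^\sigma\log^+A_1<\infty$ and $\mathbb EB_1^\sigma<\infty$ for some $\sigma>0$. Then $\zeta=\sum_{j\ge1}A_1\cdots A_{j-1}B_j$ is almost surely finite, and $\mathbb P(\zeta>z)\sim c_0z^{-\sigma}$ as $z\to\infty$, with $0<c_0<\infty$.
\end{proposition}

We apply it to independent copies of $(A(u,\xi),B(u,\xi))$, where $u$ has the law $\mu e^{-\mu u}du$ and, independently, $v$ has the law $k(\xi)\,dv$. The hypotheses hold by \eqref{AB} and Proposition \ref{prop:psi}. The variable $\zeta$ is the time needed to reach the origin after a turn at distance one. Since $B_j\ge1-A_j$ and $A_1\cdots A_j\to0$, we have $\zeta\ge1$. Put $G(z)=\mathbb P(\zeta>z)$ for $z\in\R$, and
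\begin{equation}\label{defPhi}
\Phi(t,x,v)=\mu\int_0^\infty e^{-\mu u}\,G\Big(\frac{\tau-rB(u,\xi)}{rA(u,\xi)}\Big)\,du .
\end{equation}

\begin{proposition}[Escape probability]\label{prop:Phi}
We have $0\le\Phi\le1$, $\cL_*\Phi=0$ and $\av{k\Phi}=G(\tau/r)$. If $r=\tau$ and $\xi>-1$, then $\Phi=1$. For $r\le\tau$,
\begin{equation}\label{Phibound}
c(r/\tau)^\sigma\le\Phi\le C(r/\tau)^\sigma,\qquad\text{and}\qquad(\tau/r)^\sigma\Phi\to c_0\psi_\sigma(\xi)\ \text{ as }r/\tau\to0 .
\end{equation}
\end{proposition}

\begin{proof}
Formula \eqref{defPhi} is Duhamel's formula for $(\partial_t+v\cdot\nabla_x)\Phi=\frac\mu r(\Phi-G(\tau/r))$. It also says that $\Phi=\mathbb P(B+A\zeta>\tau/r)$, where $\xi$ is fixed and $u$ is independent of $\zeta$. If $v$ is drawn from $k\,dv$, then $B+A\zeta$ has the law of $\zeta$. Hence $\av{k\Phi}=G(\tau/r)$ and $\cL_*\Phi=0$.

The value at $r=\tau$ follows from $\zeta\ge1$ and \eqref{AB}. Finally $e^{-u}\zeta\le B+A\zeta\le2e^u\zeta$ and $\sigma<\mu$. So \eqref{Phibound} follows from Proposition \ref{prop:KG} and dominated convergence.
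\end{proof}

\section{Quantization of the collapsing mass}

In this section we prove Theorem \ref{thm1}. From now on $t_*<\infty$.

First, $f$ is bounded on $[0,t_*)\times\{r\ge r_0\}$ for each $r_0>0$. Indeed, take $t_0$ with $t_*-t_0\le r_0/2$. The set $\{t\ge t_0,\ r\ge r_0/2+t-t_0\}$ contains the backward characteristics of its points down to time $t_0$. Since $T$ is bounded on this set, Gronwall's inequality applies. Duhamel's formula then shows that $f$ extends continuously to $t=t_*$, $x\ne0$. We call $\rho_*$ the corresponding density, which is integrable by Fatou's lemma.

Let
\[I=\int_V\int_0^\infty|e_1-hv|^{-3/2}\,dh\,dv=\frac1{2\pi}\int_{\R^2}\frac{dy}{|y|^{3/2}|y-e_1|}<\infty ,\]
and fix $\eps_0\in(0,1)$ with $(\|k\|_\infty+1)\eps_0I\le\frac14$. We work in a cylinder $Q=[t_0,t_*)\times\{r\le r_0\}$ with $b_0r_0\le\eps_0$, and let $\bar m$ be an upper bound for $m$ on $Q$. Outside $Q$ the solution is bounded by some $C_Q$. In the next two propositions the constants depend only on $\phi$ and $\bar m$. The first one adapts the comparison with a power of $|x|$ used in \cite{BC2}.

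\begin{proposition}[Regularity at scales of small mass]\label{prop:reg}
The following holds for all sufficiently small $\ell>0$ and all $t<t_*$. If $m(s,\ell)\le\eps_0$ for all $s\le t$, then for $s\le t$
\begin{equation}\label{reg}
f\le C\ell^{-2}\ \text{ everywhere},\qquad\rho\le C\ell^{-3/2}r^{-1/2}\ \text{ in }Q .
\end{equation}
\end{proposition}

\begin{proof}
Let $X$ be the supremum of $r^{1/2}\rho$ over $Q\cap\{s\le t\}$. For $(s,x)$ in this set,
\begin{equation}\label{duh}
f(s,x,v)\le C_Q+\int_0^\infty(\mathbf 1_QT\rho)(s-h,x-hv,v)\,dh .
\end{equation}
We integrate in $v$ and denote by $\theta$ the angle between $x$ and $v$. In $Q$ we have $T\le C/r$, so $T\rho\le CXr^{-3/2}$. By scaling and the finiteness of $I$, there is $\eta>0$ such that the pairs $(h,v)$ with
\[|x-hv|\ge r/\eta\quad\text{or}\quad h\le\eta r\quad\text{or}\quad|\sin\theta|\le\eta\]
contribute at most $\frac14Xr^{-1/2}$. Consider the remaining pairs.

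If $r\le\eta\ell$, they satisfy $|x-hv|\le\ell$, where $T\le(\|k\|_\infty+1)\eps_0/|x-hv|$. So they contribute at most $\frac14Xr^{-1/2}$.

If $r>\eta\ell$, we use the variable $r'=|x-hv|$. We have $r'\ge\eta h$ and $r'dr'=rh|\sin\theta|\,d\theta$. For fixed $h$ the integral in $v$ is therefore at most $C\bar m/(\eta^2rh^2)$. Integration over $h\ge\eta r$ gives $Cr^{-2}\le C\ell^{-3/2}r^{-1/2}$.

Thus $X\le C_Qr_0^{1/2}+\frac12X+C\ell^{-3/2}$, which is the bound for $\rho$ when $\ell$ is small. It implies $m\le C(r/\ell)^{3/2}$, and so $T\rho\le C\ell^{-3}\min\big((r/\ell)^{-1/2},(r/\ell)^{-3/2}\big)$ in $Q$. The integral of this function along any line is at most $C\ell^{-2}$. We conclude by \eqref{duh}.
\end{proof}

The second proposition says that a cone cannot keep a mass different from $0$ and $\mu$ over many scales.

\begin{proposition}\label{prop:scales}
Suppose that the cone of vertex $t_1$ lies in $Q$ for $t'\le t\le t''$, where $t''<\min(t_1,t_*)$. Then for every $\eta\in(0,1)$
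\[\Big|\int_{t'}^{t''}N\Big(1-\frac N\mu\Big)\frac{dt}{\tau_1}\Big|\le\eta\log\frac{t_1-t'}{t_1-t''}+C_\eta .\]
\end{proposition}

\begin{proof}
Let $n=\bar m+1$, so that $r\av{T}\le n$ in $Q$, and let
\[Z=\Big(\frac{r+x\cdot v}{2\tau_1}\Big)^n .\]
In the cone $0\le Z\le1$ and $(\partial_t+v\cdot\nabla_x)Z\ge nZ/r\ge\av{T}Z$. Therefore
\begin{equation}\label{Z}
\cL Z\ge\av{TZ}\ge c\Big(\frac r{\tau_1}\Big)^n\frac mr-b_0 .
\end{equation}
The total flux out of the cone is at most $\bar m$, and $b_0(t''-t')\le1$. So \eqref{cone} gives
\[\int_{t'}^{t''}\int_{r<\tau_1}\Big(\frac r{\tau_1}\Big)^n\frac mr\,f\;dt\le C .\]
Let $h(t)$ be the mass in the annulus $\eta\tau_1<r<\tau_1$. The integral of $mf$ over this annulus is at least $h^2/2$. Hence $\int h^2\,dt/\tau_1\le C\eta^{-n}$. Since $L/\tau_1\le\eta\bar m+h\le C\eta+h^2/\eta$, we find
\[\int_{t'}^{t''}\frac{L}{\tau_1^2}\,dt\le C\eta\log\frac{t_1-t'}{t_1-t''}+C_\eta .\]
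Finally $|W|\le CL\le C\tau_1$, and \eqref{virial} gives
\[\Big(\frac W{\tau_1}\Big)'=\frac N{\tau_1}\Big(1-\frac N\mu\Big)+O\Big(\frac L{\tau_1^2}+|N'|\Big).\]
We integrate and rename $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $t_1=t_*$. Then $N(t)$ decreases to a limit $N_*$. By \eqref{mono}, the function $m(t,\tau+\ell)$ is nonincreasing in $t$ for each $\ell>0$. If $N_*<\eps_0$, it follows that $m(t,\ell)\le\eps_0$ for all $t<t_*$ when $\ell$ is small. Then $f$ is bounded by Proposition \ref{prop:reg}, a contradiction. So $N_*\ge\eps_0$. Letting $t''\to t_*$ in Proposition \ref{prop:scales} gives $N_*(1-N_*/\mu)=0$. Thus $N_*=\mu$.

For $r>0$ the limit $m(t_*,r)=\lim_{t\to t_*}m(t,r)$ exists, because $f$ is bounded away from the origin. By \eqref{mono},
\begin{equation}\label{final}
\mu\le m(t_*,r)\le m(t,\tau+r),\qquad N(t)\le m(t_*,2\tau).
\end{equation}
Letting $r\to0$ and then $t\to t_*$ we get $m(t_*,0+)=\mu$. Together with the convergence away from the origin, this proves the theorem.
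\end{proof}

\section{The blow-up rate for arbitrary data}

We now prove Theorem \ref{thm2}. Unless we say otherwise, the cone has vertex $t_*$. We put
\[\delta(t)=N(t)-\mu,\qquad\ell(t)=\tau\,\delta(t).\]
Both functions decrease to zero. By \eqref{mono} we can shrink $Q$ so that $\bar m=\mu+1$. All statements are for $t$ close to $t_*$, and how close may depend on the solution. The constants $c,C$, and those implied by $\asymp$, depend only on $\phi$ and on the exponents $p,q$ below.

\begin{proposition}\label{prop:size}
We have $L\asymp W\asymp\ell>0$, and
\begin{equation}\label{cheb}
|m(t,r)-\mu|\le C\ell/r\qquad(0<r\le\tau).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{coercive}, $0<(\mu/2-1)L\le W\le(\mu+2)L$. The virial identity reads
\begin{equation}\label{vir2}
-W'=\frac N\mu\,\delta+\vartheta\,\tau|\delta'|+O(b_0W),\qquad1\le\vartheta\le\mu+2 ,
\end{equation}
while $-\ell'=\delta+\tau|\delta'|$. Both $W$ and $\ell$ vanish at $t_*$, so integration gives $W\asymp\ell$. Finally $|m-\mu|\le\delta+L/r$.
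\end{proof}

Fix $p\in(1,\sigma)$. By \eqref{diff} and \eqref{psi}, there is $\eta_p\in(0,1)$ such that $\cL\Psi_p\le-cr^{p-1}$ wherever $|m-\mu|+b_0r\le2\eta_p$. Let $a(t)$ be the smallest radius with $m(t,a)=\mu-\eta_p$. Then $0<a\le C\ell$, and in the cone
\begin{equation}\label{lyap}
\cL\Psi_p\le-cr^{p-1}\ \text{ for }r\ge a,\qquad\cL\Psi_p\le Ca^{p-1}\ \text{ for }r\le a .
\end{equation}
So we can fix $\eps=\eps(p)\in(0,\frac14]$ with the following property: if $R(t)>0$ and $R'=-\eps$, then
\begin{equation}\label{super}
\cL(R^{-p}\Psi_p)\le R^{-p}\big(-cr^{p-1}+Ca^{p-1}\big)\qquad\text{for }r\le\min(4R,\tau).
\end{equation}
Note that $\Psi_p\le2R^p$ implies $r\le4R$.

The main difficulty is to exclude fast decay of $\delta$. A priori the excess mass could sit near the boundary of the cone, far from the aggregate. We therefore use test functions supported well inside the cone, for which positivity gives one-sided inequalities.

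\begin{proposition}\label{prop:nopower}
There is no $\kappa>0$ such that $\delta\le\tau^\kappa$ for all $t$ close to $t_*$.
\end{proposition}

\begin{proof}
Suppose that there is one. Fix $p\in(2,\sigma)$, let $R=\eps\tau$, and put
\[Y(t)=\int_t^{t_*}\Big(\frac a\tau\Big)^{p-1}\frac{dt'}{\tau},\qquad\text{so that}\quad0<Y\le C\tau^{\kappa(p-1)} .\]
We shall prove that $a\le C\tau Y$. This gives $-\tau Y'\le CY^{p-1}$. Since $p>2$, it follows that $Y\ge c|\log\tau|^{-1/(p-2)}$, which is a contradiction.

The function $\varphi_1=(1-R^{-p}\Psi_p)_+$ vanishes for $r\ge\tau/2$, and $\cL\varphi_1\ge-Ca^{p-1}R^{-p}$ by \eqref{super}. Also $\int\varphi_1f\le N\to\mu$. Integrating from $t$ to $t_*$ we obtain
\begin{equation}\label{phi1}
\int\varphi_1f\le\mu+CY .
\end{equation}

Next let
\[\varphi_2=\mu r+x\cdot v-KR^{1-p}\Psi_p,\qquad\Omega(t)=\{(x,v):\varphi_2>0\},\]
where $K\ge2(\mu+1)$ will be fixed below. Then $\Omega\subset\{r\le R\}$. Put $\eta_0=(\mu-2)/8$, and choose $\theta=\theta(K)>0$ such that $KR^{1-p}\Psi_p\le\eta_0r$ for $r\le2\theta R$. Then $\{0<r\le2\theta R\}\subset\Omega$. With the cut-off $\omega=\min\big(1,(2-r/(\theta R))_+\big)$ define
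\[E(t)=\int\big[(\varphi_2)_++\omega\,r\,(m-\mu)\big]f .\]
By \eqref{cheb}, $m\to\mu$ uniformly on $\theta R\le r\le\tau$. We have $E\ge\int\omega r(m-1-\eta_0)f$, and $\omega$ is the average of the functions $\mathbf 1_{r<R'}$ over $R'\in(\theta R,2\theta R)$. So \eqref{coercive} gives
\begin{equation}\label{Elow}
E\ge\eta_0\int_{r<\theta R}rf\ge ca .
\end{equation}
The last inequality holds because the annulus $a<r<\theta R$ has mass at least $\eta_p/2$.

To estimate $E'$, set
\[m_1=m(t,\theta R),\qquad h=\int_{\Omega\cap\{r>\theta R\}}f,\qquad J=\int_\Omega\Big(\frac rR\Big)^{p-1}f\ \ge\ \theta^{p-1}h .\]
By \eqref{xv}, \eqref{super} and $R'<0$, on $\Omega$ we have
\[\cL\varphi_2\ge1-\frac{2m}\mu+(\mu-m)\xi-2b_0r+cK\Big(\frac rR\Big)^{p-1}-CK\Big(\frac aR\Big)^{p-1}.\]
By \eqref{mono},
\[\frac d{dt}\int\omega r(m-\mu)f=\int(m-\mu)f\,(\partial_t+\xi\partial_r)(\omega r)=\int_{r<\theta R}(m-\mu)\xi f+o(h).\]
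When we add the two contributions, the terms $(m-\mu)\xi$ cancel on $r<\theta R$. The term $2b_0r$ contributes at most $Cb_0E+o(h)$, by \eqref{Elow}. Thus
\[E'\ge m_1\Big(1-\frac{m_1}\mu\Big)-h-o(h)+cKJ-CK\Big(\frac aR\Big)^{p-1}-Cb_0E .\]
The first two terms add up to $-\frac{m_1}\mu(m_1+h-\mu)+o(h)$. By \eqref{phi1},
\[m_1+h=\int_\Omega f\le\int\varphi_1f+\int_\Omega R^{-p}\Psi_pf\le\mu+CY+CJ ,\]
with $C$ independent of $K$. We fix $K$ so large that $cKJ$ absorbs the resulting multiple of $J$ and leaves one $J$ to spare. That $J$ absorbs the terms $o(h)$. We arrive at
\[E'\ge-CY-C(a/\tau)^{p-1}-Cb_0E .\]
Since $E\to0$ at $t_*$, it follows that $E\le C\int_t^{t_*}\big(Y+(a/\tau)^{p-1}\big)\,dt'\le C\tau Y$. With \eqref{Elow} this proves $a\le C\tau Y$.
\end{proof}

We can now show that $\delta$ varies slowly and that the aggregate has a thin tail. The last step is close in spirit to the moment bounds of \cite{PR} for processes with negative drift.

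\begin{proposition}\label{prop:slow}
We have $\delta(t+\tau/2)/\delta(t)\to1$ as $t\to t_*$, and
\begin{equation}\label{moments}
\int_{r<\tau}r^qf\le C_q\,\ell^q\qquad\text{for all }0\le q<\sigma-1 .
\end{equation}
\end{proposition}

\begin{proof}
Fix $p\in(2,\sigma)$. With $R=\eps\tau$ and $Z$ as in \eqref{Z}, let
\[\varphi=\min(2-Z,\;R^{-p}\Psi_p),\qquad y=\int_{r<\tau}\varphi f .\]
Where the minimum is $R^{-p}\Psi_p$ we use \eqref{super}. Where it is $2-Z$ we have $r\ge c\tau$, hence $m\ge1$, and we use \eqref{Z}. In both cases $\tau\cL\varphi\le-c\varphi+C\delta^{p-1}$. Also $\varphi\ge1$ on $r=\tau$. Let a dot denote the derivative with respect to $s=-\log\tau$. Then \eqref{cone} gives
\begin{equation}\label{ode}
\dot y-\dot\delta\le-cy+C\delta^{p-1},\qquad\dot\delta\le0 .
\end{equation}

Put $d=\delta-y$. If $d\le0$ for all large $s$, then $\delta\le y$ and eventually $\dot y\le-\frac c2y$. This contradicts Proposition \ref{prop:nopower}. So $d>0$ at arbitrarily large times. As long as $d>0$, the ratio $z=d/\delta\le1$ satisfies
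\[\dot z\ge\dot d/\delta\ge c(1-z)-C\delta^{p-2}.\]
Since $\delta\to0$, the ratio eventually stays positive and tends to $1$. Then $\dot d\ge-Cd^{p-1}=-o(d)$. Because $\delta\sim d$ and $\delta$ decreases, the first claim follows. In particular $\delta$ decays more slowly than any power of $\tau$. Integrating $\dot y\le-cy+C\delta^{p-1}$ we now obtain $y\le C\delta^{p-1}$.

Finally fix $t$ and $R_0\in[\ell(t),\tau(t)]$. On the interval $t-\tau(t)\le t'\le t$ use the test function $\tilde\varphi=\min(1,R^{-p}\Psi_p)$ with $R=R_0+\eps(t-t')$. By \eqref{super} and the slow variation of $\delta$, we have $\cL\tilde\varphi\le C\ell(t)^{p-1}R^{-p}$. At the initial time $\tilde\varphi\le2^p\varphi$, and at the final time $\tilde\varphi\ge\frac12$ for $r\ge R_0$. So \eqref{cone} gives
\[\int_{R_0<r<\tau}f(t)\le C\delta^{p-1}+C(\ell/R_0)^{p-1}\le C(\ell/R_0)^{p-1}.\]
Since $p$ can be taken close to $\sigma$, this proves \eqref{moments}.
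\end{proof}

Next we exclude concentration at scales below $\ell$.

\begin{proposition}\label{prop:sup}
The bounds \eqref{reg} hold with $\ell=\ell(t)$, at all times $s\le t$. Moreover $\|\rho(t)\|_{L^\infty}\ge c\ell^{-2}$.
\end{proposition}

\begin{proof}
The lower bound follows from \eqref{cheb}. For the upper bound, we combine $L\ge c\ell$ with \eqref{moments} for some $q>1$. By H\"older's inequality there is $c_1>0$ such that the annulus $c_1\ell<r<\tau$ has mass at least $2c_1$. Therefore $m(t,c_1\ell(t))\le\mu-c_1$.

Suppose that $m(t,\theta\ell(t))>\eps_0$ with $\theta<c_1$, and consider the cone of vertex $t_1=t+\theta\ell(t)$. At the times $t'\in[t_1-c_1\ell(t),t]$ its mass is at least $\eps_0$. Since $\ell$ decreases, that mass is also at most $m(t',c_1\ell(t'))\le\mu-c_1$. Proposition \ref{prop:scales} with $\eta=\eps_0c_1/(2\mu)$ gives $\log(c_1/\theta)\le C$.

Hence there is $\theta_0>0$, depending only on $\phi$, with $m(t,\theta_0\ell(t))\le\eps_0$ for all $t$ close to $t_*$. As $\ell$ decreases to zero, we have $m(s,\theta_0\ell(t))\le\eps_0$ for all $s\le t$ once $t$ is close enough to $t_*$. We conclude by Proposition \ref{prop:reg}.
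\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We correct $\delta$ by the mass which is going to escape, and put
\[D(t)=\int_{r<\tau}(1-\Phi)f-\mu .\]
By \eqref{Phibound} and \eqref{moments} with $q>1$, we have $D=\delta+O(\delta^q)\sim\delta$. The boundary term in \eqref{cone} vanishes, so
\begin{equation}\label{Dprime}
-D'=\int_{r<\tau}f\,(\cL-\cL_*)\Phi .
\end{equation}
Since $\delta/\tau\to\infty$, we have $b_0\le\ell/r^2$ in the cone. Then \eqref{diff}, \eqref{Phibound} and \eqref{cheb} give
\begin{equation}\label{LPhi}
|\cL\Phi|=|(\cL-\cL_*)\Phi|\le C\ell\,r^{\sigma-2}\tau^{-\sigma}.
\end{equation}
With \eqref{moments} for $q=\sigma-2$ this yields $\tau|D'|\le C\delta^{\sigma-1}$.

The integrand in \eqref{Dprime} has no sign, so the opposite bound needs one more test function. Fix $t$, freeze $\ell=\ell(t)$ and $\tau=\tau(t)$, and for $t'\in[t,t+\tau/2]$ let
\[U=\Phi-K\ell\,\tau^{-\sigma}\Psi_{\sigma-1}.\]
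Inside the cone, \eqref{Phibound} shows that $U>0$ implies $r\ge cK\ell$, and that $r\ge CK\ell$ implies $U>0$. We apply \eqref{lyap} with $p=\sigma-1$, and \eqref{LPhi}. For a large fixed $K$ we get $\cL U\ge\ell^{\sigma-1}\tau^{-\sigma}$ wherever $U>0$. Since $U_+\le1$, identity \eqref{cone} gives, for any fixed $K_1\ge CK$,
\begin{equation}\label{Uplus}
\frac d{dt'}\int_{r<\tau(t')}(1-U_+)f\le-\frac{\delta^{\sigma-1}}{\tau}\int_{K_1\ell<r<\tau(t')}f .
\end{equation}

The last integral is bounded below. Indeed, if $K_1$ is large, then by \eqref{cheb} the disc $r\le K_1\ell$ has mass at least $1$ at time $t'-3K_1\ell$. By Proposition \ref{prop:sup} we have $T\le C/\ell$ in $Q$ up to time $t'$. So a fraction at least $e^{-3CK_1}$ of this mass does not turn before $t'$, and it then lies in $2K_1\ell\le r\le4K_1\ell<\tau(t')$.

On the other hand $0\le\Phi-U_+\le C\delta(r/\tau)^{\sigma-1}$. By \eqref{moments} with $q\in(\sigma-2,\sigma-1)$, replacing $U_+$ by $\Phi$ changes the integral on the left of \eqref{Uplus} by $O(\delta^{1+q})=o(\delta^{\sigma-1})$. Integrating \eqref{Uplus} and recalling the upper bound, we obtain
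\[D(t)-D(t+\tau/2)\asymp D(t)^{\sigma-1}.\]
For $D_j=D(t_*-2^{-j})$ this means $D_{j+1}^{2-\sigma}-D_j^{2-\sigma}\asymp1$. Hence $D_j\asymp j^{-\gamma}$, and
\[\delta\asymp|\log\tau|^{-\gamma},\qquad\ell\asymp\tau|\log\tau|^{-\gamma}.\]

Now \eqref{rate} is Proposition \ref{prop:sup} and \eqref{onescale} is \eqref{cheb}. For \eqref{residual} we use \eqref{final}. If $\tau=r^{1-\eta}$ with $0<\eta<1$, then $m(t,\tau+r)-N(t)\le C\ell^{-2}\tau r=Cr^\eta\delta^{-2}=o(\delta)$. Therefore
\begin{equation}\label{res2}
\delta(t_*-r/2)\le\int_{|x|<r}\rho_*\,dx\le(1+o(1))\,\delta(t_*-r^{1-\eta}),
\end{equation}
and it suffices to take $\eta=1/2$.
\end{proof}

\begin{remark}
Since $\delta>0$, the total mass of a solution which blows up is strictly larger than $M_c$. Also, by \eqref{residual}, $\rho_*$ does not belong to $L^p$ near the origin for any $p>1$.
\end{remark}

\section{The profile and the exact constants}

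We begin with a compactness statement which holds for every $\phi$. Let
\[f^t(s,x,v)=\ell(t)^2f\big(t+\ell(t)s,\ \ell(t)x,\ v\big).\]

\begin{proposition}\label{prop:compact}
Every sequence $t_n\to t_*$ has a subsequence along which $f^{t_n}$ converges locally uniformly on $\R\times\R^2\times V$. The set $\mathcal K$ of all limits is compact for this convergence, and invariant under translations in $s$. Each $g\in\mathcal K$ solves \eqref{eq} with $b=0$ and with its own mass function $m$. For all $s\in\R$ it satisfies
\begin{equation}\label{K}
0\le g\le C,\quad\int g=\mu,\quad\int r(m+\xi)g=1,\quad\int r^qg\le C_q\ \ (0\le q<\sigma-1).
\end{equation}
\end{proposition}

\begin{proof}
Denote the rescaled quantities by $f_n,\rho_n,m_n,T_n$, and put $\ell_n=\ell(t_n)$. By Proposition \ref{prop:slow}, $\ell(t_n+\ell_ns)/\ell_n\to1$ locally uniformly in $s$. So on each half-line $s\le s_0$, for large $n$, we have $f_n\le C$. In the rescaled cylinder $Q$ we have $\rho_n\le Cr^{-1/2}$, and outside it $f_n\le C_Q\ell_n^2$.

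Since $|\partial_sm_n|\le\partial_rm_n\le Cr$, a subsequence of $m_n$ converges locally uniformly. Then $T_n$ converges locally uniformly, and $\rho_n(s_n)$ converges weakly-$*$ in $L^\infty$ whenever $s_n$ converges. For $(s,x)$ in a compact set and $H$ large, Duhamel's formula and \eqref{duh} give
\begin{equation}\label{duhn}
f_n(s,x,v)=\int_0^H(T_n\rho_n)(s-h,x-hv,v)\,e^{-\int_0^h\av{T_n}(s-h',x-h'v)\,dh'}\,dh+O(H^{-1/2})+o(1).
\end{equation}

Let $(s_n,x_n)\to(s,x)$ with $x\ne0$, and integrate \eqref{duhn} in $v$ at the point $(s_n,x_n)$. For fixed $h>0$ we change variables to $r'=|x_n-hv|$, as in Proposition \ref{prop:reg}. Angles with $|\sin\theta|\le\eta$ contribute $O(\eta)$. The other angles give the integral of $\rho_n(s_n-h,r')$ against a weight which converges in $L^1(dr')$, and this integral converges. By dominated convergence in $h$, and since $\eta$ and $H$ are arbitrary, $\rho_n(s_n,x_n)$ converges. Inserting this in \eqref{duhn}, we see that $f_n(s_n,x_n,v_n)$ converges for every convergent sequence of points. This is locally uniform convergence. The limit solves the equation. Compactness of $\mathcal K$ follows by a diagonal argument, and invariance from $\ell(t_n+\ell_ns)/\ell_n\to1$.

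The slow variation of $\delta$ gives $\int_t^{t_*}\delta\,dt'\sim\ell$, and hence $\int_t^{t_*}\tau|\delta'|\,dt'=o(\ell)$. So $W\sim\ell$ by \eqref{vir2}. The moment bounds \eqref{moments} allow us to pass to the limit in $N$ and $W/\ell$, which gives \eqref{K}.
\end{proof}

From now on the kernel is that of Theorem \ref{thm3}, so that $k=1-4\xi/\mu$ and $\mu\ge4$. In this case the limit equation dissipates the Keller-Segel free energy.

\begin{proposition}\label{prop:rigid}
The only element of $\mathcal K$ is
\[g_0=\frac{\mu\lambda_0^2}{\pi(r^2+\lambda_0^2)^2},\qquad\lambda_0=\frac8{3\pi\mu^2}.\]
\end{proposition}

\begin{proof}
For $g\in\mathcal K$ write $\rho=\av{g}$ and
\[\mathcal F(s)=\int g\Big(\log g+\frac4\mu\,m\log r\Big).\]
By \eqref{K}, $\mathcal F$ is bounded and depends continuously on $g\in\mathcal K$. By \eqref{mono}, the second term has derivative $\frac4\mu\int\frac mr\xi g$. For the first term let $H_\eta(g)=(g+\eta)\log(g+\eta)-\eta\log\eta$. Then
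\[\frac d{ds}\int H_\eta(g)=\int\frac mr(k\rho-g)\log\frac{g+\eta}{\rho+\eta}\le\int\frac mr\Big(k\rho\,\frac{g-\rho}{\rho+\eta}-g\log\frac{g+\eta}{\rho+\eta}\Big).\]
We have $\av{k(g-\rho)}=-\frac4\mu\av{\xi g}$ and $g\log\frac{g+\eta}{\rho+\eta}\ge-\rho$. Letting $\eta\to0$, by dominated convergence and Fatou's lemma we get
\[\mathcal F(s_2)+\int_{s_1}^{s_2}\int\frac mr\,g\log\frac g\rho\;ds\le\mathcal F(s_1)\qquad(s_1<s_2).\]
Here $\av{g\log(g/\rho)}\ge0$, with equality only if $g=\rho$.

Suppose that $\mathcal F$ is constant. Then $g=\rho$ where $m>0$, and $g=0$ where $m=0$ and $r>0$. So there is no flux, $g$ is stationary, and $r\partial_r\rho=-\frac4\mu m\rho$. One integration gives $r\partial_rm=2m(1-m/\mu)$, that is $m=\mu r^2/(r^2+\lambda^2)$ for some $\lambda>0$. For this function
\[\int r(m+\xi)g=\frac12\int_0^\infty(\mu^2-m^2)\,dr=\frac{3\pi}8\mu^2\lambda .\]
Hence \eqref{K} forces $g=g_0$.

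Now let $g\in\mathcal K$ be arbitrary. The monotone function $\mathcal F$ has limits at $\pm\infty$. Any limit of translates $g(s_n+\cdot)$ with $s_n\to\pm\infty$ has constant free energy, and so equals $g_0$. Thus the two limits of $\mathcal F$ agree, $\mathcal F$ is constant, and $g=g_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For $w\in C^1[-1,1]$ we have
\[\cL_*(r^pw(\xi))=r^{p-1}\big[p\xi w+(1-\xi^2)w'+\mu(\av{kw}-w)\big].\]
Integration by parts on the circle gives $\av{(1-\xi^2)w'}=\av{\xi w}$. Since $\mu\av{(k-1)w}=-4\av{\xi w}$, we find
\begin{equation}\label{average}
\av{\cL_*(r^pw)}=(p-3)\av{\xi w}\,r^{p-1}.
\end{equation}
Taking $p=3$ and $w=\psi_3$, we see from \eqref{psi} that $\Lambda(3)=1$. So $\sigma=3$ and $\gamma=1$.

Next we compute $c_0\av{\xi\psi_3}$. For $0\le p<3$ let $w_p(\xi)=\mathbb E(B+A\zeta)^p$, with $\xi$ fixed as in the proof of Proposition \ref{prop:Phi}. Then
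\[r^pw_p=\int_0^\infty\frac{\mu\,e^{-\mu u(h)}}{|x+hv|}\;\mathbb E\big(h+|x+hv|\zeta\big)^p\,dh,\qquad\av{kw_p}=\mathbb E\zeta^p .\]
For $1\le p<3$ the function $w_p$ is $C^1$, and differentiation along the line gives
\begin{equation}\label{wp}
\cL_*(r^pw_p)=-p\,r^{p-1}w_{p-1}.
\end{equation}
Given $w_{p-1}$, this equation has only one bounded solution. Indeed, a bounded solution of the homogeneous equation satisfies $w=\av{kw}\psi_p$, by integration along lines and $p<\mu$. It vanishes because $\Lambda(p)\ne1$. Starting from $w_0=1$, one therefore checks by substitution that
\[w_1=\mu+\xi,\qquad w_2=2\mu^2-5+4\mu\xi+4\xi^2 .\]
By \eqref{average} and \eqref{wp}, $(3-p)\av{\xi w_p}=p\av{w_{p-1}}$. By \eqref{Phibound}, $(3-p)w_p\to3c_0\psi_3$ boundedly as $p\uparrow3$. Hence
\begin{equation}\label{c0}
c_0\av{\xi\psi_3}=\av{w_2}=2\mu^2-3 .
\end{equation}

We return to \eqref{Dprime}, multiply by $\tau^3\ell^{-2}$, and rescale $x$ by $\ell$. By \eqref{LPhi} the integrand is at most $Crf^t(0)$. This is uniformly integrable on the rescaled cone, by \eqref{moments} with $q=3/2$. The part containing $b$ tends to zero pointwise, and the rest comes from $\frac{m-\mu}r(\av{k\Phi}-\Phi)$. By Propositions \ref{prop:Phi}, \ref{prop:compact} and \ref{prop:rigid},
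\[-\frac{\tau D'}{\delta^2}\longrightarrow c_0\int(\mu-m)\,r^2(\psi_3-1)\,g_0 ,\]
where $m$ is the mass function of $g_0$. Now $(\mu-m)r^2=\lambda_0^2m$ and $\int mg_0=\mu^2/2$. Also $\av{\psi_3}-1=\av{(1-k)\psi_3}=\frac4\mu\av{\xi\psi_3}$. By \eqref{c0} the limit equals $2\mu(2\mu^2-3)\lambda_0^2$. Since $D\sim\delta$, integration gives
\[\delta\sim\frac1{2\mu(2\mu^2-3)\lambda_0^2\,|\log\tau|}=\frac{9\pi^2\mu^3}{128(2\mu^2-3)\,|\log\tau|}.\]
Consequently $\lambda_0\ell(t)\sim\lambda(t)$.

The locally uniform convergence now follows from $f^t(0)\to g_0$, after undoing the normalization. For the density it is uniform, because $\ell^2\rho(t,\ell x)\le C|x|^{-1/2}+o(1)$ on $\R^2$. The asymptotics of $\rho_*$ follow from \eqref{res2} by letting $\eta\to0$.
\end{proof}

\section*{Conclusions and perspectives}

For spherically symmetric solutions with constant speed, we have found the mass, the rate and the trace of the collapse for all kernels \eqref{kernel}. For linear bias we have also found the profile and the constants. The collapsing mass is the one predicted by the Keller-Segel system. The rate is different, and it retains the angular shape of the turning kernel. Three questions are left open.

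The first is the profile for a general $\phi$. Proposition \ref{prop:compact} gives limits which exist for all times and have the critical mass, but we do not know whether they are stationary, or unique. A positive answer would turn the two-sided bounds of Theorem \ref{thm2} into equivalents.

The second is the case of variable speeds, for instance the disc considered in \cite{BC2}. There the term $\int|v|^2f$ in the virial identity is no longer the mass, and our argument does not identify the collapsing mass.

The third is the removal of spherical symmetry. We use it to write the turning rate in terms of the enclosed mass, and the cancellation in Proposition \ref{prop:virial} depends on this. We do not know whether the law of Theorem \ref{thm2} is stable under general perturbations.

\begin{thebibliography}{99}

\bibitem{alt} W. Alt, Biased random walk models for chemotaxis and related diffusion approximations, J. Math. Biol. 9 (1980), 147--177.

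\bibitem{BC1} N. Bournaveas, V. Calvez, Global existence for the kinetic chemotaxis model without pointwise memory effects, and including internal variables, Kinet. Relat. Models 1 (2008), 29--48.

\bibitem{BC2} N. Bournaveas, V. Calvez, Critical mass phenomenon for a chemotaxis kinetic model with spherically symmetric initial data, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 1871--1895.

\bibitem{BCGP} N. Bournaveas, V. Calvez, S. Guti\'errez, B. Perthame, Global existence for a kinetic model of chemotaxis via dispersion and Strichartz estimates, Comm. Partial Differential Equations 33 (2008), 79--95.

\bibitem{BuCo} F. Buseghin, C. Collot, Classification of the dynamics of radial solutions to the 2D parabolic-elliptic Keller-Segel system, arXiv:2606.20870.

\bibitem{CY} J. A. Carrillo, B. Yan, An asymptotic preserving scheme for the diffusive limit of kinetic systems for chemotaxis, Multiscale Model. Simul. 11 (2013), 336--361.

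\bibitem{CMPS} F. Chalub, P. Markowich, B. Perthame, C. Schmeiser, Kinetic models for chemotaxis and their drift-diffusion limits, Monatsh. Math. 142 (2004), 123--141.

\bibitem{CGMN} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, Refined description and stability for singular solutions of the 2D Keller-Segel system, Comm. Pure Appl. Math. 75 (2022), 1419--1516.

\bibitem{Goldie} C. M. Goldie, Implicit renewal theory and tails of solutions of random equations, Ann. Appl. Probab. 1 (1991), 126--166.

\bibitem{HV} M. A. Herrero, J. J. L. Vel\'azquez, Singularity patterns in a chemotaxis model, Math. Ann. 306 (1996), 583--623.

\bibitem{HKS} H. J. Hwang, K. Kang, A. Stevens, Global solutions of nonlinear transport equations for chemosensitive movement, SIAM J. Math. Anal. 36 (2005), 1177--1199.

\bibitem{Kesten} H. Kesten, Random difference equations and renewal theory for products of random matrices, Acta Math. 131 (1973), 207--248.

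\bibitem{Miz} N. Mizoguchi, Refined asymptotic behavior of blowup solutions to a simplified chemotaxis system, Comm. Pure Appl. Math. 75 (2022), 1870--1886.

\bibitem{ODA} H. G. Othmer, S. R. Dunbar, W. Alt, Models of dispersal in biological systems, J. Math. Biol. 26 (1988), 263--298.

\bibitem{PR} R. Pemantle, J. S. Rosenthal, Moment conditions for a sequence with negative drift to be uniformly bounded in $L^r$, Stochastic Process. Appl. 82 (1999), 143--155.

\bibitem{RS} P. Rapha\"el, R. Schweyer, On the stability of critical chemotactic aggregation, Math. Ann. 359 (2014), 267--377.

\bibitem{Struwe} M. Struwe, Equivariant wave maps in two space dimensions, Comm. Pure Appl. Math. 56 (2003), 815--823.

\bibitem{Suzuki} T. Suzuki, Free Energy and Self-Interacting Particles, Birkh\"auser, Boston, 2005.

\end{thebibliography}

\end{document}
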